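\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\renewcommand{\H}{\mathbb H}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{statement}{Statement}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\large\textbf{Classification of traveling waves and nondispersive solutions\\ for the focusing Davey--Stewartson II equation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\textbf{Abstract.} We find all traveling waves of finite mass for the focusing Davey--Stewartson II equation. Their masses are exactly the triangular multiples of the mass of the lump, and no other solution stays localized for all positive times. We also describe the nonscattering solutions which are compact up to translations and dilations. Their blow-up exponents are exactly the rational numbers in $(1/2,1]$ with odd denominator. One of these solutions disproves a conjecture of Klein and Stoilov.

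\section{Introduction}

The subject of this article is the focusing Davey--Stewartson II equation
\begin{equation}\label{DS}
i\partial_tu+(\partial^2+\db^2)u+2(w+\bar w)u=0,\qquad w=\partial\db^{-1}|u|^2,
\end{equation}
where $u=u(t,z)\in\C$, $z=x+iy$, $\partial=\frac12(\partial_x-i\partial_y)$, $\db=\frac12(\partial_x+i\partial_y)$, and $\db^{-1}$ is the convolution with $1/(\pi z)$.

Equation (\ref{DS}) is a $(2+1)$-dimensional analog of the cubic Schr\"odinger equation, integrable by means of the Dirac equation on the plane. A \emph{solution} on an interval $I$ is a function $u\in C(I;L^2)\cap L^4_{loc}(I;L^4)$ satisfying (\ref{DS}) in distributions. Ghidaglia and Saut \cite{GS1} proved that every $u_0\in L^2$ gives rise to a unique local solution and that the mass $\|u(t)\|_2^2$ is conserved. They also proved that $U(t)=e^{it(\partial^2+\db^2)}$ maps $L^2(\C)$ boundedly to $L^4(\mathbb R\times\C)$. Put
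\[
e_\xi(z)=e^{i(\xi z+\bar\xi\bar z)},\qquad \gamma_s(z)=e^{is(z^2+\bar z^2)}.
\]
The Galilean and the pseudoconformal transformations (see \cite{O})
\begin{equation}\label{sym}
G_\xi u(t,z)=e_\xi(z)\gamma_{-t}(\xi)\,u(t,z-2\xi t),\qquad
\mathcal Pu(t,z)=\frac{\gamma_{1/4t}(z)}{2|t|}\,u\Big(-\frac1{4t},\frac z{2t}\Big)
\end{equation}
take solutions to solutions. They preserve the mass and the space-time $L^4$ norm. Throughout, $1/4t$ means $1/(4t)$.

We consider two classes of solutions. A solution on $[0,\infty)$ is called \emph{localized} if, for some function $X(t)$,
\[
\lim_{R\to\infty}\ \sup_{t\geqslant0}\int_{|z-X(t)|>R}|u(t,z)|^2=0 .
\]
Traveling waves $e^{i\omega t}V(z-ct)$ with $V\in L^2\cap L^4$ are localized. So are breathers, i.e.\ solutions which are periodic in time in a moving frame. A solution with maximal forward interval $[0,T)$ is called \emph{nondispersive} if $u\notin L^4([0,T)\times\C)$ and, for some $X(t)$ and $\kappa(t)>0$, the functions
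\[
\kappa(t)\,|u(t,X(t)+\kappa(t)\,\cdot\,)|,\qquad 0\leqslant t<T,
\]
form a precompact subset of $L^2$. Concentration-compactness arguments lead to solutions of this kind.

The lump $(1+|z|^2)^{-1}$, a stationary solution of mass $\pi$, was found in \cite{APP}. Ozawa \cite{O} applied $\mathcal P$ to it and obtained a solution which blows up at the scale $T-t$. The instability of the lump was studied in \cite{GK,P}, and necessary conditions for systems of this type to have traveling waves were given in \cite{GS2}. Many time-dependent rational solutions were constructed in \cite{MS,VA,GH,T}. Klein and Stoilov \cite[Section 3.2]{KS} left open whether the lump is the only localized stationary solution. They also conjectured \cite[Conjecture 1.1]{KS} the following: if $u_0\in C^\infty\cap L^2$, $|u_0|$ has a single global maximum and the solution blows up at time $T$, then it is the sum of a lump of scale $\sim T-t$ and a bounded function. (Their unknown is $2u(2t,z)$.)

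Our answers involve the quaternions $\H=\C+\C j$, where $j^2=-1$ and $jc=\bar cj$ for $c\in\C$. The number $i$ in $\partial$, $\db$ multiplies from the left. Spaces of $\H$-valued functions are right vector spaces, and their dimensions are taken over $\H$. Let $E$ be a space of polynomials $\sum z^lc_l$, $c_l\in\H$, with a basis $F_1,\dots,F_N$, and let
\[
\mathcal W=\big((i\partial)^nF_k\big)_{0\leqslant n<N,\ 1\leqslant k\leqslant N}.
\]
Replace each entry $c_1+c_2j$ of $\mathcal W$ by $\big(\begin{smallmatrix}c_1&c_2\\-\bar c_2&\bar c_1\end{smallmatrix}\big)$ and denote the determinant of the resulting matrix by $\tau_E(z)\geqslant0$. Where $\tau_E\ne0$, define complex functions $a_E$, $Q_E$ by
\begin{equation}\label{QE}
a_E+Q_Ej=\text{the last entry of the row }\big((i\partial)^NF_1,\dots,(i\partial)^NF_N\big)\mathcal W^{-1}.
\end{equation}
They are rational in $x,y$ and independent of the basis. We call $E$ \emph{admissible} if $\tau_E$ has no zeros.

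Let $\mathcal U_m$ be the set of upper triangular $m\times m$ matrices over $\H$. Let $J\in\mathcal U_m$ have ones just above the diagonal and zeros elsewhere. For $C\in\mathcal U_m$ let $E_C$ be spanned by
\begin{equation}\label{EC}
F_k=P_k+\sum_{l\leqslant k}P_l'\,C_{lk},\qquad P_k(z)=\frac{(-i)^{k-1}z^{2k-1}}{(2k-1)!},\qquad 1\leqslant k\leqslant m.
\end{equation}
We write $Q_C=Q_{E_C}$ and call $C$ admissible if $E_C$ is. The Toeplitz matrices $C=\sum_{n<m}c_nJ^n$ form a copy of $\H^m$ in $\mathcal U_m$.

Our main results are the next two theorems.

\begin{theorem}\label{th1}
\begin{enumerate}
\item Every nonzero localized solution of (\ref{DS}) equals $G_\xi Q_C$ for some $\xi\in\C$, $m\geqslant1$ and some admissible Toeplitz matrix $C\in\mathcal U_m$. In particular, every breather is a traveling wave.
\item For each admissible Toeplitz $C\in\mathcal U_m$, the function $Q_C$ is a stationary solution of mass $\pi m(m+1)/2$. Different matrices give different solutions. For every $m\geqslant1$ these matrices form an open, dense and connected subset of $\H^m$.
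\end{enumerate}
\end{theorem}

The value $m=1$ gives the lump with its translations, dilations and phases. Thus the lump is unique below the mass $3\pi$. At this mass uniqueness fails: the family $m=2$ contains $3|z|^2/(1+|z|^6)$.

\begin{theorem}\label{th2}
Let $\mathcal B$ be the set of rational numbers in $[0,1/2)$ with odd denominator. Let $u$ be a nondispersive solution of (\ref{DS}) on $[0,T)$.
\begin{enumerate}
\item If $T=\infty$, then $u=G_\xi v$, where $v(t)=Q_{C(t)}$ and $C(t)=e^{tJ}Ce^{-tJ}$, for some $\xi$, $m$ and $C\in\mathcal U_m$. For some $\beta\in\mathcal B$ the functions $t^\beta v(t,t^\beta\,\cdot\,)$ converge in $L^2$ to a stationary solution as $t\to\infty$.
\item If $T<\infty$, then $u$ is obtained from a solution of item 1 by $\mathcal P$ and shifts of time. For some $z_*\in\C$ and $L(t)=(T-t)^{1-\beta}$, the functions $L(t)u(t,z_*+L(t)\,\cdot\,)$ converge in $L^2$ to a stationary solution as $t\to T$.
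\item Every $\beta\in\mathcal B$ occurs in both cases.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Conjecture 1.1 of \cite{KS} is false, both for the rate and for the profile.
\end{corollary}

We make no claim about the rates of blow-up solutions outside the nondispersive class.

The proof adapts the scheme by which Novikov \cite{N} and Kazeykina \cite{K} excluded solitons of the Novikov--Veselov equation. The motion of a localized wave is compatible with the evolution of the scattering data only if these data vanish. The eigenfunctions are then holomorphic in the spectral parameter, and Liouville's theorem identifies them. Like \cite{K}, we also use polynomially growing solutions to control exceptional points. For (\ref{DS}) such points cannot be excluded, and Liouville's theorem yields rational functions instead of constants. The main new step is Lemma \ref{conc}, which makes this argument work with nothing but an $L^2$ bound.

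We use one estimate from the work of Nachman, Regev and Tataru \cite{NRT} on the defocusing equation. Wronskian formulas such as (\ref{QE}) are classical, and families close to $Q_{C(t)}$ appear in \cite{GH}. The stationary solutions are quaternionic relatives of the Adler--Moser polynomials \cite{AM}. For comparison, Liu, Wei and Yang \cite{LWY} classified the lump-type traveling waves of KP-I and also met triangular numbers. Martel and Merle \cite{MM} proved a rigidity theorem for localized solutions near the soliton of the critical generalized KdV equation.

Section \ref{sec2} collects what we need from scattering theory, and Section \ref{sec3} treats the functions $Q_E$. In Section \ref{sec4} we state four lemmas and deduce the main results. The lemmas are proved in Section \ref{sec5}. Some computations are left to the Appendix.

\section{Direct scattering for the Dirac equation with a square integrable potential}\label{sec2}

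Let $D_R=\{|\lambda|<R\}$. Integrals are taken with respect to area unless otherwise indicated. For a complex function $f\in L^2(\C)$ and an $\H$-valued function $\psi(\lambda)$ put
\[
L_f\psi=\db_\lambda\psi-fj\psi,\qquad T_f\psi=\db_\lambda^{-1}(fj\psi).
\]
Solutions of $L_f\psi=0$ are taken in $L^4_{loc}$, so they belong to $W^{1,4/3}_{loc}$. Note that
\begin{equation}\label{gauge}
L_{e_{-z}\gamma_{-t}p}\,\mu=0\iff L_p\big(e^{i\lambda z+it\lambda^2}\mu\big)=0 .
\end{equation}
The map $(c_1+c_2j)^\top=c_1+\bar c_2j$ reverses products. Integration by parts gives $\int\varphi^\top iL_f\psi=-\int(L_{\bar f}\varphi)^\top i\psi$ for compactly supported $\psi$. Hence, for real $\chi\in C_c^\infty$,
\begin{equation}\label{green}
\int\varphi^\top i\,(\db\chi)\,\psi=0\quad\text{if }L_{\bar f}\varphi=L_f\psi=0\text{ near }\operatorname{supp}\chi .
\end{equation}

\begin{statement}\label{gauss}
If $\psi\not\equiv0$ solves $L_f\psi=0$ in a domain, then $\log|\psi|\in L^1_{loc}$ and $\partial\db\log|\psi|^2\geqslant-|f|^2$. In particular, $\psi\neq0$ almost everywhere.
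\end{statement}

This is a form of the Gauss equation of surface theory; compare the quaternionic Pl\"ucker formula of \cite{FLPP}. A proof is given in subsection \ref{A1}.

Let $\hat p(z)=\frac1\pi\int e_{-z}p$. This transform is unitary, and $\widehat{\gamma_{-s}p}=U(s)\hat p$. Put
\[
g_p(\cdot,z)=\db^{-1}_\lambda(e_{-z}p),\qquad h_p(z)=\|g_p(\cdot,z)\|_4 .
\]
By \cite[Corollary 2.2]{NRT}, $h_p^2\lesssim\|p\|_2M\hat p$, where $M$ is the Hardy--Littlewood maximal operator. Consequently
\begin{equation}\label{h}
\|h_p\|_4\lesssim\|p\|_2,\qquad \|h_{\gamma_sp}(z)\|_{L^8(ds\,dz)}\lesssim\|p\|_2 ,
\end{equation}
and $g_p$ is defined for all $p\in L^2$ by continuity. We show in subsection \ref{A2} that
\begin{equation}\label{hdecay}
\|h_{\gamma_sp}\|_4\to0\quad\text{as }|s|\to\infty .
\end{equation}

By the Hardy--Littlewood--Sobolev inequality, $T_f$ acts in $L^4$ with norm $\lesssim\|f\|_2$. It is compact for $f\in C_c^\infty$, hence for all $f\in L^2$. The \emph{exceptional set} $Z(p)$ consists of those $z$ for which $I-T_{e_{-z}p}$ is not invertible. We call $p$ \emph{regular} if $Z(p)=\varnothing$.

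\begin{statement}\label{res}
For $p\in L^2$ the set $\{(s,z):z\in Z(\gamma_sp)\}$ is compact. On any closed set disjoint from it, the operators $(I-T_{e_{-z}\gamma_sq})^{-1}$ exist and are uniformly bounded for all $q$ close to $p$ in $L^2$.
\end{statement}

\begin{proof}
Let $\phi=e_{-z}\gamma_s$. Then $T_{\phi p}\psi=T_p(\bar\phi\psi)$, and $\phi\to0$ weak-$*$ in $L^\infty$ as $|s|+|z|\to\infty$. Since $T_p$ is compact, $\|T_p\bar\phi T_p\|\to0$, and so $\|T_{\phi p}^2\|\to0$. It remains to use $(I-T)^{-1}=(I+T)(I-T^2)^{-1}$ and the Lipschitz dependence of $T_f$ on $f$.
\end{proof}

Let $p\in L^2$ have compact support, $z\notin Z(p)$ and $f=e_{-z}p$. The only solution of $L_f\mu=0$ with $\mu-1\in L^4$ is
\[
\mu=1+(I-T_f)^{-1}(g_pj)=1+\lambda^{-1}\alpha_p(z)+O(\lambda^{-2}),\qquad \alpha_p=\frac1\pi\int fj\mu .
\]
The \emph{scattering data} $a_p$, $Sp$ are the complex functions defined by $\alpha_p=a_p+(Sp)j$.

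The Beurling transform is invertible in $L^4$, so $\|\partial^{-1}f\|_4\lesssim h_p(z)$. Therefore, if $\sigma\in L^4$ and $\db\sigma\in L^{4/3}$,
\begin{equation}\label{dual}
\int fj\sigma=-\int(\partial^{-1}f)\,j\,\db\sigma=O\big(h_p(z)\|\db\sigma\|_{4/3}\big).
\end{equation}
Plancherel's formula gives, for compactly supported $p,q$,
\begin{equation}\label{quad}
\frac1\pi\int e_{-z}p\,j\,(1+g_qj)=\hat p\,j+i\db^{-1}\big(\hat p\,\overline{\hat q}\big).
\end{equation}
Inserting $\mu=1+g_pj+T_f(\mu-1)$ into the integral for $\alpha_p$, we obtain
\begin{equation}\label{alpha}
\alpha_p=\hat p\,j+i\db^{-1}|\hat p|^2+R_p,\qquad R_p(z)=\frac1\pi\int(\partial^{-1}f)\,\bar f\,(I-T_f)^{-1}(g_pj).
\end{equation}
For arbitrary $p\in L^2$ we take (\ref{alpha}) as the definition of $\alpha_p$, almost everywhere outside $Z(p)$. By H\"older's inequality,
\begin{equation}\label{lip}
|R_p|\lesssim h_p^2,\qquad |R_p-R_q|\lesssim(h_p+h_q)h_{p-q}+\|p-q\|_2(h_p+h_q)^2 .
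\end{equation}
The constants depend only on bounds for $\|p\|_2$, $\|q\|_2$ and the two inverse operators.

\begin{statement}\label{scat}
Let $p\in L^2$.
\begin{enumerate}
\item If $q\to p$ in $L^2$ and a closed set $K$ is disjoint from $Z(p)$, then $Sq\to Sp$ in $L^2(K)$ and $a_q\to a_p$ in $L^1_{loc}(K)$.
\item If $q(\lambda)=R\,(e_{-\zeta}p)(R\lambda)$ with $R>0$, then $Z(q)=R(Z(p)-\zeta)$ and $\alpha_q(z)=R^{-1}\alpha_p(\zeta+z/R)$.
\item If $p$ is regular, then $\|Sp\|_2=\|p\|_2$ and $a_p=i\db^{-1}|Sp|^2$.
\item Let $\gamma_{-s}p$ be regular for all $s$ in a closed, possibly unbounded, interval $I$. Then $v(s)=S(\gamma_{-s}p)$ is a solution of (\ref{DS}), $v\in L^4(I\times\C)$, and $\|v(s)-U(s)\hat p\|_2\to0$ as $|s|\to\infty$ in $I$.
\end{enumerate}
\end{statement}

\begin{proof}
Item 1 follows from (\ref{h}), (\ref{lip}) and Statement \ref{res}. Item 2 is a change of variables.

For $p\in C_c^\infty$ the identity $\db a_p=i|Sp|^2$ is derived in subsection \ref{A3}. By item 1 it holds for all regular $p$. Thus the complex part $R'$ of $R_p$ lies in $L^2$ and satisfies $\db R'=i(|Sp|^2-|\hat p|^2)\in L^1$. The Fourier transform of the right side is continuous, and it stays in $L^2$ after division by the frequency. Hence it vanishes at the origin, which gives $\|Sp\|_2=\|p\|_2$. The function $R'-\db^{-1}\db R'$ is entire and lies in weak $L^2$, so it is zero. This proves item 3.

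The estimates in item 4 follow from (\ref{h}), (\ref{hdecay}) and (\ref{lip}). These also show that, near the given $p$, the map $p\mapsto v$ is Lipschitz into $C_b(I;L^2)\cap L^4(I\times\C)$. So it suffices to verify (\ref{DS}) for $p\in C_c^\infty$, where it follows from subsection \ref{A3} and item 3.
\end{proof}

\section{Rational solutions}\label{sec3}

Let $E$ be an $N$-dimensional space of polynomials. Let $d_1<\dots<d_N$ be the degrees of its nonzero elements, and $o_1(z)<\dots<o_N(z)$ their orders of vanishing at $z$. Put
\[
d=\sum_k(d_k-k+1),\qquad n(z)=\sum_k(o_k(z)-k+1).
\]
The space $E$ has a unique basis of the form
\begin{equation}\label{ech}
F_k=z^{d_k}+\sum_{l<d_k,\ l\notin\{d_1,\dots,d_N\}}z^lc_{kl}.
\end{equation}
Convergence of spaces with given degrees means convergence of the $c_{kl}$. We write
\[
E(t)=e^{it\partial^2}E,\qquad E^R=\{F(Rz):F\in E\}.
\]
Both spaces have the same degrees as $E$. The coefficients of $E^R$ are $R^{l-d_k}c_{kl}$, and
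\begin{equation}\label{scale}
Q_{E^R}(z)=RQ_E(Rz),\qquad E(t)^R=e^{itR^{-2}\partial^2}E^R .
\end{equation}

We pass to the spectral variable in the manner of \cite{SW}. For a germ $\psi$ of an $\H$-valued meromorphic function at $\lambda=0$, let $F_\psi(z)$ be the coefficient of $\lambda^{N-1}$ in $e^{-i\lambda z}\psi$. Then
\begin{equation}\label{jet}
e^{-i\lambda z}\psi=\sum_{n\geqslant0}\lambda^{N-1-n}(i\partial)^nF_\psi(z)+O(\lambda^N).
\end{equation}
The map $\psi\mapsto F_\psi$ is onto the polynomials, and its kernel consists of the germs $O(\lambda^N)$. Put $V_E=\{\psi:F_\psi\in E\}$, so that $V_{E(t)}=e^{-it\lambda^2}V_E$. By (\ref{jet}), if $\tau_E(z)\ne0$, there is exactly one polynomial in $1/\lambda$
\begin{equation}\label{baker}
\mu_E=1+\sum_{l\geqslant1}\lambda^{-l}(a_l+b_lj)\quad\text{with}\quad e^{i\lambda z}\mu_E\in V_E ,
\end{equation}
and $a_1=a_E$, $b_1=Q_E$. In subsection \ref{A3} we check that
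\begin{equation}\label{rec}
\db a_l=i\,\bar b_1b_l,\qquad b_{l+1}=i\partial b_l+b_1a_l .
\end{equation}

\begin{statement}\label{rat}
\begin{enumerate}
\item The polynomial $\tau_E$ has finitely many zeros, namely the points with $n(z)\geqslant1$. Moreover, $a_E=i\partial\log\tau_E$, and
\[
\nu_E:=\partial\db\log\tau_E=|Q_E|^2+\pi\sum_zn(z)\delta_z
\]
is a measure of total mass $\pi d$.
\item If $E_n\to E$, then $\nu_{E_n}\to\nu_E$ vaguely. If $E$ is admissible, then so is $E_n$ for large $n$, and $Q_{E_n}\to Q_E$ in $L^2$.
\item $Q_{E(t)}$ is a solution of (\ref{DS}) on every interval on which $E(t)$ is admissible.
\item An admissible space of a given dimension is determined by $Q_E$.
\item If $\nu_E=\pi d\,\delta_{z_0}$, then $E$ is spanned by the powers $(z-z_0)^{d_k}$.
\end{enumerate}
\end{statement}

\begin{proof}
As $R\to\infty$, the space $E^R$ tends to the span of the $z^{d_k}$, whose Wronskian is a nonzero multiple of $z^d$. Hence $\tau_E=c|z|^{2d}+$ terms of lower degree, with $c>0$ depending only on the $d_k$ in the basis (\ref{ech}). The same scaling gives $a_l,b_l=O(|z|^{-l})$ at infinity, locally uniformly in $E$. Scaling towards a point $z_0$ gives $\tau_E\sim c'|z-z_0|^{2n(z_0)}$ with $c'>0$.

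We have $d\mathcal W=-i\,dz\,A\mathcal W$, where $A$ is a companion matrix with trace $a_E+Q_Ej$. Therefore $d\log\tau_E=2\Re(-ia_E\,dz)$, that is, $a_E=i\partial\log\tau_E$. By (\ref{rec}), $\partial\db\log\tau_E=|Q_E|^2$ outside the zeros. So $\log\tau_E$ is subharmonic, and the asymptotics above give the atoms and the total mass. This proves item 1.

In item 2 the subharmonic functions $\log\tau_{E_n}$ are locally bounded above and converge outside a finite set, hence in $L^1_{loc}$. Admissibility persists because the leading term of $\tau_{E_n}$ is fixed. Then $Q_{E_n}\to Q_E$ pointwise with equal norms, hence in $L^2$.

Item 3 follows from subsection \ref{A3}, item 2 and the decay of $a_1,b_1$. This decay gives $Q_E\in L^4$ and $a_E=i\db^{-1}|Q_E|^2$.

If $E$ is admissible, then (\ref{rec}) and the decay of $a_l$ determine $\mu_E$ from $b_1$. The germs $\psi_n=\partial_x^n(e^{i\lambda z}\mu_E)|_{z=0}$, $0\leqslant n<N$, belong to $V_E$ and have the form $(i\lambda)^n+$ lower powers. By (\ref{jet}) the polynomials $F_{\psi_n}$ are independent, so they span $E$. This proves item 4.

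The elements of $E$ of degree at most $d_k$ have $k$ different orders at $z_0$, so $o_k(z_0)\leqslant d_k$. If $n(z_0)=d$, all these inequalities are equalities. Then some element of degree at most $d_k$ vanishes to order $d_k$, which proves item 5.
\end{proof}

The spaces with degrees $1,3,\dots,2m-1$ are exactly the $E_C$, $C\in\mathcal U_m$. Since $i\partial^2P_k=P_{k-1}$, with $P_0=0$, we have
\begin{equation}\label{Ct}
E_C(t)=E_{C(t)},\qquad C(t)=e^{tJ}Ce^{-tJ}.
\end{equation}
Thus $E_C(t)$ is constant if and only if $C$ commutes with $J$, i.e.\ is a Toeplitz matrix.

\section{Proofs of Theorems \ref{th1}, \ref{th2} and Corollary \ref{cor}}\label{sec4}

We first state four lemmas, to be proved in Section \ref{sec5}. A sequence $p_n$ is called \emph{concentrating} if it is bounded in $L^2(\C)$ and tends to zero in $L^2(|\lambda|>\delta)$ for every $\delta>0$.

\begin{lemma}\label{conc}
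Let $p_n$ be concentrating. After passing to a subsequence, there is a space $E$ with the following properties.
\begin{enumerate}
\item Every compact set $K\subset\{\tau_E\ne0\}$ is disjoint from $Z(p_n)$ for large $n$. Moreover, $Sp_n\to Q_E$ in $L^2(K)$ and $a_{p_n}\to a_E$ in $L^1(K)$.
\item Suppose that $a_{p_n}=i\db^{-1}\nu_n$ almost everywhere outside $Z(p_n)$, where the $\nu_n$ are positive measures with bounded masses. Then $\nu_n\to\nu_E$ vaguely.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{atom}
Let $q_n$ be regular, $q_n\to p$ in $L^2$, and $|Sq_n|^2\to\nu$ vaguely. Then every point of $Z(p)$ is an atom of $\nu$.
\end{lemma}

\begin{lemma}\label{dyn}
Let $u$ be a solution on an interval containing $t_0$ and $t_0+t$, where $t\ne0$. Then $\gamma_{1/4t}u(t_0)$ is regular, and
\begin{equation}\label{formula}
u(t_0+t,z)=\frac{\gamma_{1/4t}(z)}{2|t|}\,S\big(\gamma_{1/4t}u(t_0)\big)\Big(\frac z{2t}\Big).
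\end{equation}
\end{lemma}

\begin{lemma}\label{adm}
\begin{enumerate}
\item The Toeplitz matrices in $\mathcal U_m$ which are not admissible form a closed semialgebraic set of real codimension at least $2$ in $\H^m$.
\item If $m=2r$, then $cJ^r$ is admissible for some $c\in\H$.
\end{enumerate}
\end{lemma}

In Steps 1--3 below, $u$ is a nonzero solution on $[0,\infty)$ which is localized or nondispersive, and $u_0=u(0)$. We use the following observation.

\smallskip
$(*)$ \emph{Let $R_n\to\infty$ and let $R_n^2|u(t_n,R_n\,\cdot\,)|^2$ converge vaguely to a measure $\nu$. If $\nu$ has an atom at $\zeta$, then $\nu=\|u_0\|_2^2\delta_\zeta$. If $u$ is localized and $\nu\ne0$, then $\nu$ has an atom.}
\smallskip

Indeed, put $\kappa=1$ in the localized case, so that $\kappa(t_n)/R_n\to0$. In the nondispersive case an atom forces the same limit, since otherwise a subsequence of the densities would be uniformly integrable. In both cases all of the mass except $o(1)$ then lies in a disc of radius $o(1)$, and $(*)$ follows.

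\medskip\noindent\textbf{Step 1. The scattering data vanish outside one point.}
By Lemma \ref{dyn}, $\gamma_su_0$ is regular for all $s>0$, and
\[
\rho_t:=4t^2|u(t,2t\,\cdot\,)|^2=|S(\gamma_{1/4t}u_0)|^2 .
\]
Suppose that $u_0$ is regular too. By Statement \ref{scat}, $u\in L^4([0,\infty)\times\C)$, so $u$ is not nondispersive. Also $\rho_t\to|Su_0|^2\not\equiv0$ in $L^1$, so by $(*)$ it is not localized. Hence there exists $\zeta\in Z(u_0)$. By Lemma \ref{atom} and $(*)$, $\rho_t\to\|u_0\|_2^2\delta_\zeta$ as $t\to\infty$. Replacing $u$ by $G_{-\zeta}u$, we may assume that $\zeta=0$.

\medskip\noindent\textbf{Step 2. The solution is rational.}
Take $t_n\to\infty$ and put $p_n(\lambda)=2t_n\big(\gamma_{-1/4t_n}u(t_n)\big)(-2t_n\lambda)$. This sequence is concentrating by Step 1. Apply Lemma \ref{dyn} to the solution $u(t,-z)$, going from time $t_n$ back to time $0$. Together with item 2 of Statement \ref{scat}, it shows that $p_n$ is regular and
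\[
Sp_n=\gamma_{1/4t_n}u_0\to u_0\quad\text{in }L^2 .
\]
Lemma \ref{conc}, with $\nu_n=|Sp_n|^2$, gives a space $E$ with $u_0=Q_E$ and $\nu_E=|u_0|^2$. Since $\nu_E$ has no atoms, $E$ is admissible.

If $1\in E$, we replace $E$ by $i\partial E$, which changes neither $Q_E$ nor admissibility. As $u_0\ne0$, after finitely many replacements we have $N\geqslant1$ and $d_1\geqslant1$.

By uniqueness, $u(t)=Q_{E(t)}$ as long as $E(t)$ is admissible. At a first time $t_1$ where admissibility fails, we would still have $u(t_1)=Q_{E(t_1)}$ almost everywhere. Its mass would be at most $\pi(d-1)$, contrary to conservation of mass. Thus $E(t)$ is admissible and $u(t)=Q_{E(t)}$ for all $t\geqslant0$.

\medskip\noindent\textbf{Step 3. Large time behavior.}
The coefficients $c_{kl}(t)$ of $E(t)$ are polynomials in $t$. Let $E_0$ be the span of the $z^{d_k}$. By (\ref{scale}), $E(t)^{\sqrt t}\to e^{i\partial^2}E_0$. Therefore, with the convention $\deg0=0$,
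\begin{equation}\label{beta}
\beta:=\max_{k,l}\frac{\deg c_{kl}}{d_k-l}\leqslant\frac12 .
\end{equation}
The limit $E_\infty=\lim_{t\to\infty}E(t)^{t^\beta}$ exists. If $\beta=0$, then $E(t)=E=E_\infty$.

Let $\beta>0$. We claim that $\nu_{E_\infty}$ is not a single atom. Otherwise $E_\infty$ is spanned by the $(z-z_0)^{d_k}$. By (\ref{beta}) the coefficient $c_{1,d_1-1}(t)$ is constant, so the corresponding coefficient $-d_1z_0$ of $E_\infty$ is zero. Then $z_0=0$ and $E_\infty=E_0$, which contradicts the definition of $\beta$.

The nonzero measure $\nu_{E_\infty}$ is the vague limit of $t^{2\beta}|u(t,t^\beta\,\cdot\,)|^2$. By $(*)$ and the claim, it has no atoms and $u$ is not localized. We conclude that $E_\infty$ is always admissible, and that $\beta=0$ if $u$ is localized.

The case $\beta=1/2$ is impossible. Indeed, $e^{i\partial^2}E_0$ has a basis of complex polynomials, whose Wronskian has degree $d\geqslant1$ and so has a zero. Hence $\beta<1/2$, and for every real $s$
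\[
e^{is\partial^2}E_\infty=\lim_{t\to\infty}E(t+st^{2\beta})^{t^\beta}=E_\infty .
\]
So $Q_{E_\infty}$ is a stationary solution. By Statement \ref{rat} it is the $L^2$ limit of $t^\beta u(t,t^\beta\,\cdot\,)$.

Since $i\partial^2E_\infty\subset E_\infty$, each degree $d_k\geqslant2$ is accompanied by the degree $d_k-2$. As $d_1\geqslant1$, the degrees are $1,3,\dots,2N-1$. Thus $E=E_C$ for some $C\in\mathcal U_N$, and the denominators in (\ref{beta}) are odd. If $\beta=0$, then $C$ is Toeplitz by (\ref{Ct}). This proves item 1 of both theorems.

Item 2 of Theorem \ref{th1} follows from Statement \ref{rat}, formula (\ref{Ct}) and item 1 of Lemma \ref{adm}, since $d=m(m+1)/2$ for the space $E_C$.

\medskip\noindent\textbf{Step 4. Finite time.}
Let $u$ be nondispersive with $T<\infty$. Define $v$ on $[1/4T,\infty)$ by $u(t)=\mathcal Pv(t-T)$. After a shift of time $v$ is nondispersive, because $\mathcal P$ acts on $|v(s)|$ by a dilation and a reflection. Hence $v=G_\xi\tilde v$, where $s^\beta\tilde v(s,s^\beta\,\cdot\,)$ converges to a stationary solution. By (\ref{sym}), $\mathcal PG_\xi\tilde v(t,z)=\mathcal P\tilde v(t,z+\xi)$. Take $z_*=-\xi$. At the scale $L(t)$ the quadratic phase factor tends to $1$, because $L(t)^2/(T-t)\to0$. This proves item 2 of Theorem \ref{th2}.

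\medskip\noindent\textbf{Step 5. All exponents occur.}
The lump gives $\beta=0$. Let $\beta=n/(2r+1)$ with $1\leqslant n\leqslant r$. Take $m=2r$ and $c$ from Lemma \ref{adm}. Let $B\in\mathcal U_m$ have the entries $B_{l,l+r-n}=l^n$ and zeros elsewhere. The operator $\operatorname{ad}J$ moves each diagonal to the next one and takes first differences, so $(\operatorname{ad}J)^nB=n!\,J^r$. For $C=cB$ we get
\[
C(t)=c\sum_{k=0}^n\frac{t^k}{k!}(\operatorname{ad}J)^kB .
\]
The dilation $E\mapsto E^R$ multiplies the $l$-th diagonal above the main one by $R^{-2l-1}$. For $R=t^\beta$ the $k$-th term becomes $O(t^{-(n-k)(1-2\beta)})$, and $E_C(t)^{t^\beta}\to E_{cJ^r}$.

Hence $C(t)$ is admissible for large $t$, and $t^\beta Q_{C(t)}(t^\beta\,\cdot\,)\to Q_{cJ^r}$ in $L^2$. Also $\|Q_{C(t)}\|_4^4\gtrsim t^{-2\beta}$, which is not integrable. After a shift of time this is a nondispersive solution with exponent $\beta$, and $\mathcal P$ gives one with $T<\infty$. Theorem \ref{th2} is proved. \qed

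\begin{proof}[Proof of Corollary \ref{cor}]
Let $E$ be spanned by $z$ and $z^3+z^2j+2+j$. Up to a constant factor of modulus one, $Q_{E(t)}$ equals
\[
v(t,z)=\frac{2\bar z\,\big(3(1+2it)z-z^3-2\big)}{4|1-z^3|^2+|1+2it-z^2|^2}.
\]
The denominator vanishes only at $(t,z)=(0,1)$. So $v$ is a smooth solution of mass $3\pi$ for $t>0$, and
\[
t^{1/3}v(t,t^{1/3}z)\to\frac{3i|z|^2}{1+|z|^6}\quad\text{in }L^2\text{ as }t\to\infty .
\]
For $0<t\leqslant1$ the square root of the denominator is $\gtrsim(t+|z-1|)(1+|z|)^2$. The numerator equals $2\bar z\big(3z(1+2it-z^2)-2(1-z^3)\big)$. It follows that $t|v(t,1+t\eta)|\lesssim(1+|\eta|)^{-1}$. As $t\to+0$,
\[
t|v(t,1+t\eta)|\to\frac3{9|\eta|^2+|\eta-i|^2}\quad\text{in }C^2_{loc},
\]
and this limit has a single maximum, which is nondegenerate. Hence $|v(t_0)|$ has a single global maximum if $t_0>0$ is small.

Put $T=1/4t_0$ and $u(t)=\mathcal Pv(t-T)$. Then $u(0)$ satisfies the hypotheses of the conjecture. However, $u$ concentrates the mass $3\pi$ at the scale $(T-t)^{2/3}$, with a profile which vanishes at its center. Every disc of radius $O(T-t)$ carries mass $o(1)$.
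\end{proof}

\section{Proofs of Lemmas \ref{conc}--\ref{adm}}\label{sec5}

The proof of Lemma \ref{conc} rests on the following compactness property.

\begin{lemma}\label{comp}
Let $p_n$ be concentrating, with $\|p_n\|_2^2\leqslant\pi N$. Let $L_{p_n}\psi_n=0$ in $D_R$, and let $\psi_n$ be bounded in $L^1(D_R\setminus D_{R'})$ for some $R'<R$. Then a subsequence of $\psi_n$ converges in $L^4_{loc}(D_R\setminus0)$ to a holomorphic function which has at most a pole of order $N$ at $0$.
\end{lemma}

\begin{proof}
Put $\Phi_n=\frac1\pi\log|\lambda|^2*(1_{D_R}|p_n|^2)$. These functions are uniformly bounded above in $D_R$. By Statement \ref{gauss}, $\log|\psi_n|^2+\Phi_n$ is subharmonic or identically $-\infty$. The mean value inequality bounds it from above on each circle $|\lambda|=\varrho\in(R',R)$. By the maximum principle,
\begin{equation}\label{pole}
|\psi_n|^2\lesssim e^{-\Phi_n}\quad\text{on compact subsets of }D_R .
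\end{equation}
Fix $\delta>0$. The part of $\Phi_n$ coming from $D_\delta$ is bounded on $D_R\setminus D_{2\delta}$. The rest comes from a mass $\varepsilon_n\to0$. By Jensen's inequality, used as in \cite{BM}, the factor it contributes to $e^{-2\Phi_n}$ is at most an average of the functions $|\lambda-\xi|^{-4\varepsilon_n/\pi}$, $\xi\in D_R$.

So $\psi_n$ is bounded in $L^4_{loc}(D_R\setminus0)$, and $\db\psi_n\to0$ in $L^{4/3}_{loc}(D_R\setminus0)$. Locally, $\psi_n$ therefore differs from a bounded sequence of holomorphic functions by $o(1)$ in $L^4$. Hence a subsequence converges to a holomorphic $\psi$. Along a further subsequence $\Phi_n\to N'\log|\lambda|^2$ almost everywhere, with $N'\leqslant N$. Then (\ref{pole}) gives $|\psi|\lesssim|\lambda|^{-N'}$ near $0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{conc}]
Fix an integer $N\geqslant1$ with $\|p_n\|_2^2\leqslant\pi N$. Fix real functions $\chi_0\in C_c^\infty(D_2)$ and $\chi\in C_c^\infty(D_4)$, equal to $1$ on $D_1$ and $D_3$ respectively. Put $\Omega=\{|\lambda|>1\}$.

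\emph{(a) Construction of $E$.}
Let $q_n=1_{D_3}\bar p_n$. We look for solutions of $L_{q_n}\varphi=0$ in the form $\varphi=P+\rho$, where $P$ is a polynomial in $\lambda$ of degree less than $N$ and $\rho\in L^4$. The equation reads $(I-T_{q_n})\rho=T_{q_n}P$. Since $I-T_{q_n}$ has index zero, these solutions form a space of dimension at least $N$. They are holomorphic for $|\lambda|>3$, and by Statement \ref{gauss} a nonzero one cannot vanish identically on the circle $|\lambda|=4$. Choose $N$ of them, $\varphi_{n,1},\dots,\varphi_{n,N}$, orthonormal over $\H$ in $L^2$ of this circle.

Their Laurent series show that they are bounded in $L^2(D_R\setminus D_4)$ for every $R$. By Lemma \ref{comp}, along a subsequence $\varphi_{n,k}\to\varphi_k$ in $L^4_{loc}(\C\setminus0)$. The limits are orthonormal Laurent polynomials containing only the powers $\lambda^{-N},\dots,\lambda^{N-1}$.

For $\varphi=\sum\lambda^lc_l$ and $\psi=\sum\lambda^lc_l'$ put $\langle\varphi,\psi\rangle=\sum_lc_l^\top\,i\,c'_{-1-l}$. Consider the germs $\psi=O(\lambda^{-N})$ with $\langle\varphi_k,\psi\rangle=0$ for all $k$. They include all germs $O(\lambda^N)$, and the $N$ conditions are independent. Hence they form the space $V_E$ of an $N$-dimensional space of polynomials $E$. For $\psi$ holomorphic in $D_3\setminus0$ we have $\int\varphi_k^\top i(\db\chi_0)\psi=-\pi\langle\varphi_k,\psi\rangle$. Passing to the limit in (\ref{green}), we conclude:
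\begin{equation}\label{type}
\text{every limit given by Lemma \ref{comp} with $R=3$ belongs to }V_E .
\end{equation}

\emph{(b) An estimate in $\Omega$.}
Let $z_n\to z$ in $K$, $f_n=e_{-z_n}p_n$ and $c\in\{0,1\}$. Suppose that $\rho_n\in L^4$ is bounded in $L^4(\Omega)$ and
\[
\rho_n=T_{f_n}\rho_n+H_n,\qquad H_n\text{ holomorphic in }D_3,\qquad H_n\to c1_{D_3}\text{ in }L^4 .
\]
We claim that
\begin{equation}\label{claim}
T_{f_n}\rho_n\to c\,(\mu_E(\cdot,z)-1)\quad\text{in }L^4(\Omega).
\end{equation}
It suffices to prove this along a further subsequence of any subsequence. By (\ref{gauge}), Lemma \ref{comp} and (\ref{type}), we may assume that $\rho_n\to\tilde\mu$ in $L^4_{loc}(D_3\setminus0)$, where $e^{i\lambda z}\tilde\mu\in V_E$. Next, $T_{1_\Omega f_n}\rho_n\to0$ in $L^4$. The functions $T_{1_{D_1}f_n}\rho_n$ are holomorphic in $\Omega$, vanish at infinity and are bounded in $L^4(\Omega)$. So a subsequence of them converges in $L^4(|\lambda|>2)$.

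It follows that $\tilde\mu$ extends holomorphically to $\C\setminus0$, tends to $c$ at infinity, and $T_{f_n}\rho_n\to\tilde\mu-c$ in $L^4(\Omega)$. By Liouville's theorem $\tilde\mu$ is a polynomial in $1/\lambda$. The uniqueness in (\ref{baker}) gives $\tilde\mu=c\mu_E$, which is (\ref{claim}).

Now let $f=e_{-z}p_n$. For large $n$, uniformly in $z\in K$,
\begin{equation}\label{ext}
\|\rho\|_{L^4(\Omega)}\lesssim\|H\|_4\quad\text{if }\rho\in L^4,\ \rho=T_f\rho+H,\ H\text{ holomorphic in }D_3 .
\end{equation}
Otherwise there would be a sequence with $\|\rho_n\|_{L^4(\Omega)}=1$ and $H_n\to0$, contradicting (\ref{claim}) with $c=0$. Taking $H=0$ and using Statement \ref{gauss}, we see that $I-T_f$ is injective. Hence $K\cap Z(p_n)=\varnothing$. By (\ref{ext}) and (\ref{claim}) with $c=1$,
\begin{equation}\label{mu0}
\mu^0:=1+T_f(I-T_f)^{-1}1_{D_3}\quad\text{satisfies}\quad\sup_{z\in K}\|\mu^0-\mu_E\|_{L^4(\Omega)}\to0 .
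\end{equation}

\emph{(c) Convergence of the scattering data.}
By item 1 of Statement \ref{scat} we may replace $p_n$ by $1_{D_{R_n}}p_n$ with $R_n>4$ large enough. This does not affect (\ref{type}), so part (b) still applies, and now $\mu$ is defined. Put
\[
p'=(1-\chi)p_n,\quad p''=1_{\C\setminus D_3}p_n,\quad h'=h_{p'},\quad h''=h_{p''}.
\]
Then $p',p''\to0$ in $L^2$, so $h',h''\to0$ in $L^4$. We have $\mu-\mu^0=(I-T_f)^{-1}(g_{p''}j)$. Hence (\ref{ext}) and (\ref{mu0}) give
\[
\|\mu-\mu_E\|_{L^4(\Omega)}\lesssim h''(z)+o(1).
\]
Write
\[
\alpha_{p_n}=-\frac1\pi\int(\db\chi)\mu+\frac1\pi\int e_{-z}p'j\mu .
\]
The first term equals $a_E+Q_Ej+O(h'')+o(1)$. On the support of $p'$ we have $\mu=1+g_{p''}j+\sigma$, where $\sigma=(1-\chi_0)(\mu-1-g_{p''}j)$. Since $\db(\mu-1-g_{p''}j)=fj(\mu-1_{\C\setminus D_3})$, we have $\|\db\sigma\|_{4/3}\lesssim1+h''$. Now (\ref{dual}) and (\ref{quad}) yield, uniformly on $K$,
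\[
\alpha_{p_n}-a_E-Q_Ej=\widehat{p'}\,j+i\db^{-1}\big(\widehat{p'}\,\overline{\widehat{p''}}\big)+O(h'+h''+h'h'')+o(1).
\]
The second term on the right is complex valued and tends to zero in $L^1(K)$. The others tend to zero in $L^2(K)$. This proves item 1.

For item 2, let $\nu$ be a vague limit point of $\nu_n$. The operator $\db^{-1}$ maps test functions to continuous functions vanishing at infinity. So $\db^{-1}\nu_n\to\db^{-1}\nu$ in distributions along the subsequence. By item 1, $\db^{-1}\nu=\partial\log\tau_E$ almost everywhere. Both distributions are locally integrable functions, hence $\nu=\nu_E$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{atom}]
By items 1 and 3 of Statement \ref{scat}, $a_p=i\db^{-1}\nu$ outside $Z(p)$. Let $\zeta\in Z(p)$. Apply Lemma \ref{conc} to
\[
p_n(\lambda)=n\,(e_{-\zeta}p)(n\lambda),\qquad \nu_n(A)=\nu(\zeta+A/n).
\]
Since $0\in Z(p_n)$ for all $n$, we must have $\tau_E(0)=0$, so $\nu_E(\{0\})\geqslant\pi$. On the other hand, $\nu_E=\lim\nu_n=\nu(\{\zeta\})\delta_0$.
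\end{proof}

\begin{proof}[Proof of Lemma \ref{dyn}]
Let $t_0=0$ and $t>0$; negative $t$ is treated in the same way. By Statement \ref{res} there is a first $T_*>0$ for which $\gamma_{1/4T_*}u_0$ is not regular, unless there is none, in which case we put $T_*=\infty$.

On $(0,T_*)$ the right side of (\ref{formula}) is $\mathcal Pv$, where $v(s)=S(\gamma_{-s}u_0)$. The convolution kernel of $U(t)$ is $(2\pi|t|)^{-1}\gamma_{1/4t}$, so $\mathcal P$ takes $U(s)\hat u_0$ to $U(t)u_0$. By item 4 of Statement \ref{scat}, $\mathcal Pv$ is a solution, lies in $L^4((0,T')\times\C)$ for $T'<T_*$, and tends to $u_0$ in $L^2$ at time $0$. By uniqueness it coincides with $u$ wherever both are defined.

Suppose that $T_*\leqslant t$. As $t'\uparrow T_*$, the densities $|S(\gamma_{1/4t'}u_0)|^2$ converge in $L^1$ to $4T_*^2|u(T_*,2T_*\,\cdot\,)|^2$. This limit has no atoms, contrary to Lemma \ref{atom}. Hence $t<T_*$.
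\end{proof}

\begin{proof}[Proof of Lemma \ref{adm}]
Recall that $\tau_{E_C}(z)=0$ if and only if some nonzero $F=\sum F_kx_k$ vanishes to order at least $m$ at $z$. Here the $F_k$ are given by (\ref{EC}).

1. Let $C=\sum c_lJ^l$ and $n=\lceil m/2\rceil$. At $z=0$ the condition says that $x_k=0$ for $k\leqslant m-n$ and
\[
\sum_{k>m-n}c_{k-l}\,x_k=0,\qquad l=1,\dots,n .
\]
Fix $x\ne0$ and let $k_0$ be the last index with $x_{k_0}\ne0$. The equations with $l=n,\dots,1$ successively express $c_{k_0-n},\dots,c_{k_0-1}$ through the other coefficients. Up to right multiples, $x$ ranges over a manifold of real dimension $4(n-1)$. So the set where $\tau_{E_C}(0)=0$ has dimension at most $4(m-n)+4(n-1)=4m-4$.

Translations in $z$ preserve degrees and commute with $i\partial^2$. They therefore act on Toeplitz matrices, by polynomial maps. The matrices which are not admissible are the translates of the set above, so they form a semialgebraic set of dimension at most $4m-2$. It is closed by Statement \ref{rat}.

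2. Let $c=c'+c''j$ with $c'\ne0$. For $k=1,\dots,r$ we have $F_k=P_k$ and $F_{r+k}=P_{r+k}+P_k'c$. The orders of these polynomials at the origin are $0,1,\dots,m-1$, so $\tau(0)\ne0$.

Let $F$ vanish to order $m$ at $z\ne0$. Put $n_k=2r+2k-1$ and $n_k'=2k-2$, the degrees of $P_{r+k}$ and $P_k'$. Define
\[
\Pi(s)=\prod_{k=1}^m(s-2k+1),\qquad \Lambda_l(s)=\frac{\Pi(s)}{(s-n_l)\Pi'(n_l)},\qquad y_k=P_{r+k}(z)\,x_{r+k}.
\]
Since $\deg\Lambda_l<m$, the polynomials $\Lambda_l(z\partial)F$, $l=1,\dots,r$, vanish at the point $z$. This reads
\begin{equation}\label{matrix}
\big((-i)^rz^{2r+1}I+c'A+c''A\Theta(z)j\big)y=0,\qquad A_{lk}=\Lambda_l(n_k')\frac{n_k!}{n_k'!},
\end{equation}
where $\Theta$ is diagonal with entries $P_{r+k}/\overline{P_{r+k}}=\pm e^{2in_k\arg z}$. If $y=0$, then $F$ has degree less than $m$, so $F=0$. Thus it suffices to make the matrix in (\ref{matrix}) invertible.

Counting signs gives $A_{lk}=(-1)^{r+l+k}\sigma_l\sigma_k'/(n_l-n_k')$, where $\sigma_l,\sigma_k'>0$ and $n_l>n'_k$. By Cauchy's determinant formula, the minors of a given order of the matrix $(\sigma_l\sigma_k'/(n_l-n_k'))$ are nonzero and have the same sign. Following Gantmacher and Krein, apply Perron's theorem to its exterior powers. It shows that $A$ has real, nonzero, distinct eigenvalues $\omega_1,\dots,\omega_r$.

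Let the real matrix $Y$ diagonalize $A$. Conjugation by $Y$ turns the matrix in (\ref{matrix}) into
\[
\operatorname{diag}\big((-i)^rz^{2r+1}+c'\omega_l\big)+c''\tilde\Theta(z)j,\qquad \tilde\Theta_{ll}=\omega_l\sum_k(Y^{-1})_{lk}Y_{kl}\,\Theta_{kk}.
\]
The coefficients in the last sum add up to $1$, and the frequencies $2n_k$ are distinct. So each $\tilde\Theta_{ll}$ vanishes only on finitely many rays. Choose $\arg c'$ so that no root of the polynomials $(-i)^rz^{2r+1}+c'\omega_l$ lies on these rays.

Near a root of the $l$-th polynomial, the other polynomials are bounded away from zero. After elimination of the other unknowns, the coefficient of the $l$-th unknown has $j$-component $c''\tilde\Theta_{ll}(z)+O(|c''|^2)$. This is nonzero for small $c''\ne0$. Thus $\tau>0$ in fixed neighborhoods of the roots. Outside them $\tau>0$ for $c''=0$. This persists for small $c''$, because the leading term of $\tau$ is fixed.
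\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Statement \ref{gauss}}\label{A1}

First let $f$ and $\psi$ be smooth. Denote by $\partial_1,\partial_2$ the derivatives in $\Re\lambda$, $\Im\lambda$. Where $\psi\ne0$, put $A=(\partial_1\psi)\psi^{-1}$ and $B=(\partial_2\psi)\psi^{-1}$, and let $A'',B''$ be their $j$-components. Then $A+iB=2fj$ and $\partial_2A-\partial_1B=BA-AB$. Also
\[
\partial_1\log|\psi|=\Re A=-\Re(iB),\qquad \partial_2\log|\psi|=\Re B=\Re(iA).
\]
Hence
\[
\Delta\log|\psi|=\Re\big(i(BA-AB)\big)=-2\,\Im(A''\overline{B''})\geqslant-\tfrac12|A''+iB''|^2=-2|f|^2 .
\]
Let $\partial\db\Phi=|f|^2$. At the zeros of $\psi$ the function $\log|\psi|^2+\Phi$ equals $-\infty$. So it is subharmonic in the whole domain, unless $\psi\equiv0$.

In the general case take a small disc $D$ with $\|T_{1_Df}\|<1/2$, and $f_n\in C_c^\infty(D)$ tending to $1_Df$ in $L^2$. The function $H=\psi-T_{1_Df}\psi$ is holomorphic in $D$. The solutions $\psi_n\in L^4(D)$ of $\psi_n-T_{f_n}\psi_n=H$ are smooth and tend to $\psi$ in $L^4(D)$. The functions
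\[
\log|\psi_n|^2+\tfrac1\pi\log|\lambda|^2*|f_n|^2
\]
are subharmonic or identically $-\infty$, and they are locally uniformly bounded above. By \cite[Theorem 4.1.9]{H}, such a sequence either tends to $-\infty$ locally uniformly, or has a subsequence converging in $L^1_{loc}$ to a subharmonic function. So in each small disc either $\psi=0$ or the assertion holds. Connectedness completes the proof.

\subsection{Proof of formula (\ref{hdecay})}\label{A2}

By (\ref{h}) we may take $p\in C_c^\infty(D_R)$. Let $|s|\geqslant1$ and write $e_{-z}\gamma_s=e^{i\phi}$, so that $|\db_\lambda\phi|=|2s\lambda-z|$. If $q\in C_c^\infty$ vanishes near $z/2s$, integration by parts gives
\[
\|\db^{-1}(e^{i\phi}q)\|_4\lesssim\|q/\db\phi\|_4+\|\db(q/\db\phi)\|_{4/3}.
\]
For $|z|>4R|s|$ this yields $h_{\gamma_sp}(z)\lesssim1/|z|$. For the remaining $z$, cut $p$ smoothly at distance $\delta$ from $z/2s$. The near part has $L^{4/3}$ norm $O(\delta^{3/2})$, and the far part contributes $O(|s|^{-1}\delta^{-1/2})$. With $\delta=|s|^{-1/2}$ we get $h_{\gamma_sp}\lesssim|s|^{-3/4}$. Altogether $\|h_{\gamma_sp}\|_4^4\lesssim1/|s|$.

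\subsection{Derivation of the equations for the scattering data}\label{A3}

This is the usual dressing argument (see \cite{BC}). We treat two cases together, away from the exceptional points and the zeros of $\tau$, respectively. In the first, $p\in C_c^\infty$, $\mu$ corresponds to the potential $\gamma_{-t}p$, and $V$ is the space of solutions of $L_p\psi=0$. In the second, $\mu=\mu_{E(t)}$ and $V=V_E$. In both cases $\mu$ is smooth in $(t,z)$, and for large $\lambda$
\[
\mu=\mu'+\mu''j=1+\sum_{l\geqslant1}\lambda^{-l}\alpha_l,\qquad\alpha_l=a_l+b_lj .
\]
The function $\psi=e^\theta\mu$, $\theta=i\lambda z+it\lambda^2$, belongs to $V$, and so do its derivatives in $t,x,y$ and their right multiples. If such a combination has the form $e^\theta(c+O(1/\lambda))$ at infinity, then by uniqueness it equals $\psi c$.

First,
\[
\tfrac12e^{-\theta}(\psi_x+\psi_yi)=\db\mu'+(\partial\mu''+i\lambda\mu'')j=ib_1j+O(1/\lambda).
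\]
Hence this expression equals $\mu\,ib_1j$. In components,
\[
\db\mu'=i\bar b_1\mu'',\qquad(\partial+i\lambda)\mu''=ib_1\mu'.
\]
Comparing coefficients gives (\ref{rec}), and in particular $\db a_1=i|b_1|^2$.

Second,
\[
e^{-\theta}(\psi_t+\psi_{xy})=\mu_t+\mu_{xy}-2\lambda\partial\mu=-2\partial\alpha_1+O(1/\lambda),
\]
so this expression equals $-2\mu\,\partial\alpha_1$. The $j$-component of the coefficient of $\lambda^{-1}$ is
\[
\partial_tb_1+\partial_x\partial_yb_1-2\partial b_2=-2a_1\partial b_1-2b_1\overline{\partial a_1}.
\]
Substitute $\partial_x\partial_y=i(\partial^2-\db^2)$ and $b_2=i\partial b_1+a_1b_1$. The result is
\[
i\partial_tb_1+(\partial^2+\db^2)b_1+2(w+\bar w)b_1=0,\qquad w=-i\partial a_1 .
\]
This is (\ref{DS}) whenever $a_1=i\db^{-1}|b_1|^2$.

\end{document}
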